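\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\lab}{\ell}

\title{Fully Dynamic Exact Flows and Vertex Connectivity\\ with Polynomial Dependence on the Flow Value}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We give a fully dynamic algorithm for exact all-pairs maximum flow in undirected graphs with edge and vertex capacities. For a threshold $c$, it answers any query $(s,t)$ with the minimum of $c$ and the maximum $s$-$t$ flow. For every constant $\delta>0$, updates and queries take $c^{O(1/\delta)}n^{\delta}$ amortized time. The algorithm is randomized and works against an adaptive adversary.

In particular, both $c$-edge-connectivity and $c$-vertex-connectivity queries can be supported in $n^{o(1)}$ time for every $c=n^{o(1)}$. Under the OMv conjecture this range of $c$ cannot be extended. To our knowledge, subpolynomial time was previously known for edge connectivity only up to $c=(\log n)^{o(1)}$ [Jin--Sun, FOCS'21], and for vertex connectivity only for constant $c$.

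The main tool is an exact dynamic vertex sparsifier whose size, recourse and running time are all polynomial in $c$. Earlier fast constructions enumerate the small cuts near each terminal. Ours covers all of these cuts at once, by routing a single flow from the terminals into regions that no small cut encloses.
\end{abstract}

\section{Introduction}

Chen, Goranci, Henzinger, Peng and Saranurak~\cite{CGHPS} showed that a vertex sparsifier which can be updated with small recourse yields a fast dynamic algorithm, by stacking such sparsifiers in a hierarchy. For maximum flow, their sparsifier loses a factor of about $\log n$. This paper asks how far the same program can go with no loss at all.

Some restriction is necessary. Under the OMv conjecture, maintaining the size of a maximum bipartite matching on $c$ vertices takes $c^{1-o(1)}$ amortized time~\cite{HKNS,Dahlgaard}. This is an undirected flow problem with unit vertex capacities and value at most $c$. Exact algorithms are therefore measured against a bound $c$ on the flow value. With unit capacities this is the classical problem of dynamic $c$-edge-connectivity or $c$-vertex-connectivity. The cases $c\le2$ have polylogarithmic solutions~\cite{HLT}, and Jin and Sun~\cite{JS} obtained $n^{o(1)}$ time for edge connectivity when $c=(\log n)^{o(1)}$. The fast sparsifiers in this line of work enumerate small cuts and take time exponential in $c$. This leaves an exponential gap to the lower bound.

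We show that the true dependence on $c$ is polynomial, for edge and vertex capacities alike.

\begin{theorem}\label{thm:main}
Let $c,k\ge1$ be integers. Let $G$ be a simple undirected graph on $n$ vertices, initially without edges, whose vertices have fixed capacities in $\{1,2,\dots\}\cup\{\infty\}$. A randomized data structure supports the following operations:
\begin{enumerate}
\item \textsc{Insert}$(u,v,a)$: insert the edge $uv$ with positive integer capacity $a$.
\item \textsc{Delete}$(e)$: delete the edge $e$.
\item \textsc{MaxFlow}$(s,t)$: return the minimum of $c$ and the maximum $s$-$t$ flow value, ignoring the capacities of $s$ and $t$. If the value is less than $c$, also return a minimum cut.
\end{enumerate}
The amortized time per operation is $\bigl(c\cdot2^{\sqrt{\log n}}\bigr)^{O(k)}\,n^{O(1/k)+o(1)}$. Over polynomially many operations chosen by an adaptive adversary, all answers are correct with high probability.
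\end{theorem}

The theorem and its proof have the following consequences.
\begin{enumerate}
\item Taking $k$ constant gives time $c^{O(1/\delta)}n^\delta$ for every constant $\delta>0$.
\item Taking $k$ to be about $\sqrt{\log n/(\log c+\sqrt{\log n})}$ gives time $n^{o(1)}$ for every $c=n^{o(1)}$. By the lower bound above, under OMv this is exactly the range in which subpolynomial time is possible.
\item Statically, all vertex cuts of size less than $c$ between terminals $T$ are preserved by a graph with $|T|\,c^{O(1)}m^{o(1)}$ edges, which can be computed in time $c^{O(1)}m^{1+o(1)}$ (Corollary~\ref{cor:static}).
\end{enumerate}
Our bounds are amortized, and the exponent of $c$ grows as $\delta$ decreases. We do not address flows of large value. In particular, we do not settle the question in~\cite{CGHPS} of whether $(1+\epsilon)$-approximation is hard.

\subsection{Related work}

\paragraph{Exact dynamic connectivity.}
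Sparsification~\cite{EGIN} gives update times polynomial in $n$ for several small values of $c$. Algebraic methods~\cite{Sankowski} handle vertex connectivity with update time superlinear in $n$. The closest result to ours is that of Jin and Sun~\cite{JS}. It is deterministic and worst-case, while ours has a much larger range of $c$ and allows vertex capacities. For the \emph{global} minimum edge cut, subpolynomial time is known for values of superpolylogarithmic size~\cite{EHL}, and sublinear time is known for all values in simple graphs~\cite{KK}. These algorithms do not answer $s$-$t$ queries.

\paragraph{Approximate dynamic flows.}
After~\cite{CGHPS}, expander hierarchies gave an $n^{o(1)}$-approximation in $n^{o(1)}$ time~\cite{GRST}, and hierarchies of $j$-trees gave a polylogarithmic approximation in small polynomial time~\cite{GHKMZ}. In partially dynamic graphs, $(1\pm\epsilon)$-approximate all-pairs flows can be maintained in $\tilde O_\epsilon(n^2)$ total time~\cite{GKPZZ}.

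\paragraph{Vertex sparsifiers for small cuts.}
Kratsch and Wahlstr\"om~\cite{KW} preserve all vertex cuts between $|T|$ terminals on $O(|T|^3)$ vertices, in polynomial time. For edge cuts of size at most $c$, sparsifiers of size $|T|c^{O(1)}$ can be built in time $m(c\log n)^{O(c)}$~\cite{CDKL} or, up to logarithmic factors in the size, in polynomial time~\cite{Liu}. For vertex cuts, an almost-linear construction is known with size and time exponential in $c^2$~\cite{SY}.

\paragraph{Techniques we build on.}
The hierarchy is that of~\cite{CGHPS}, and combining it with expanders for small cuts follows~\cite{CDKL,JS}. Section~\ref{sec:dec} adapts known tools to vertex cuts: the cut-matching game~\cite{KRV}, bounded-height push-relabel~\cite{HRW}, expander pruning~\cite{SW}, boundary-linkedness~\cite{GRST}, and batching~\cite{NSW}. Vertex versions of expander decomposition also appear in~\cite{LS}. Our enclosure test is a local cut search in the style of~\cite{FNSYY}, and compressing regions with small boundary is protrusion replacement~\cite{BFLPST}. The new ingredient is the covering argument of Section~\ref{sec:cluster}.

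\subsection{Technical Overview}

One level of the hierarchy must shrink the graph by a factor much larger than its recourse. For a parameter $D$, we split the graph into expanding clusters that share about $m/D$ vertices, which become terminals. In a cluster, every cut of size less than $c$ has a side with at most $cD$ edges. Keeping a region of that size around every terminal would not shrink the graph, and a terminal can lie in exponentially many such sides.

We therefore look for a cover that does not depend on the terminals. Fix a threshold $c'$ somewhat larger than $c$, and call a small vertex set with at most $c'$ neighbors an \emph{enclosure}. A bottom-up pass over a spanning forest cuts the cluster into connected \emph{groups}. Each group is just too large to be enclosed, yet it is covered by $c'+2$ enclosures. The small side of a cut cannot contain a whole group, so it meets at most $c'$ groups.

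We then make each group a sink of capacity $1/(c'+1)$ and send $c$ units of flow from each terminal. This fills only $\mathrm{poly}(c')$ groups per terminal. A small side can absorb less than one unit in total. Since cut sizes are integers, the flow shows that each small side can be shrunk into the filled groups without enlarging the cut. Everything else can be merged into one uncuttable vertex. Each enclosure that remains has few boundary vertices, so~\cite{KW} compresses it to size $\mathrm{poly}(c')$, independently of $D$.

Two points need more care. First, deletions create new small cuts. We prune clusters so that a small side contains few vertices that have lost edges. The rest of that side was then an enclosure from the start, so the groups never need rebuilding. Second, a vertex of high degree can separate off many tiny components. These \emph{flaps} get no sinks and are covered by a separate rule.

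\section{Fully-Dynamic Algorithms via Exact Vertex Sparsifiers}\label{sec:meta}

From now on graphs are uncapacitated and may have loops and parallel edges. We identify a graph $X$ with its edge set, and write $V(S)$ for the set of endpoints of $S\subseteq X$. Let
\[
\partial_X S=V(S)\cap V(X\setminus S),\qquad \lambda_X(S)=|\partial_XS|.
\]
The vertices of $V(S)\setminus\partial_XS$ are \emph{private} to $S$. The function $\lambda_X$ is symmetric and submodular, so
\begin{equation}\label{eq:posi}
\lambda_X(S\setminus Q)+\lambda_X(Q\setminus S)\le\lambda_X(S)+\lambda_X(Q).
\end{equation}
For a vertex set $L$, let $E(L)$ be the set of edges incident with $L$, and let $N(L)$ be the set of its neighbors outside $L$. The parameter $N$ bounds $c$ and the number of edges. ``With high probability'' means with probability $1-N^{-a}$ for any desired constant $a$.

\subsection{Mimicking networks}

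\begin{definition}
A \emph{separation} is a partition $(L,Z,R)$ of the vertices into three possibly empty sets, with no edge between $L$ and $R$. Its \emph{order} is $|Z|$. A graph $H$ \emph{mimics} $X$ on a common vertex set $T$ if every separation of order less than $c$ in either graph agrees on $T$ with a separation of the other graph of at most the same order.
\end{definition}

Mimicking is transitive. It is also preserved under gluing. Suppose that $T_1$ contains every vertex of $X_1\subseteq X$ that lies in $\partial_XX_1\cup T$. If we replace $X_1$ by a graph that mimics it on $T_1$ and has no other vertex in common with the rest, then the result mimics $X$ on $T$. To see this, exchange the part of a separation that lies in $X_1$.

\begin{theorem}[\cite{KW}]\label{thm:kw}
Given a graph and a vertex set $T'$, one can find in randomized polynomial time a set $Y$ of $O(|T'|^3)$ vertices such that, for all $A,B\subseteq T'$, the set $Y$ contains a minimum $(A,B)$-vertex cut. Cuts may intersect $A\cup B$. The failure probability is exponentially small in the size of the input.
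\end{theorem}

\begin{lemma}\label{lem:gadget}
Given $X$ and $T$, one can compute in time $\mathrm{poly}(|X|,c,\log N)$ a graph with $(c|T|)^{O(1)}$ edges that mimics $X$ on $T$ with high probability. We call it a \emph{gadget}.
\end{lemma}
\begin{proof}
Delete the edges between terminals, replace each terminal by $c$ twins, and apply Theorem~\ref{thm:kw} to the set of twins. The gadget $H$ has vertex set $T\cup(Y\cap V(X))$. Two of its vertices are adjacent if $X$ has a path between them with no interior vertex in $V(H)$.

The neighbors of each component of $X-V(H)$ form a clique of $H$. So every separation of $H$ extends to $X$ with the same separator.

Conversely, let $(L,Z,R)$ be a separation of $X$ with $|Z|<c$. Let $A$ be the twins of $T\cap(L\cup Z)$, and let $B$ be the twins of $T\cap(R\cup Z)$. A minimum $(A,B)$-cut inside $Y$ consists of $A\cap B$ and at most $|Z\setminus T|<c$ further vertices. It therefore spares a twin of every terminal outside $Z$. No edge joins $T\cap L$ to $T\cap R$, so the non-twin vertices of this cut, together with $T\cap Z$, separate these two sets in $X$. The resulting separation has its separator in $V(H)$, and it restricts to a separation of $H$.
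\end{proof}

\subsection{The hierarchy}

Sections~\ref{sec:dec} and~\ref{sec:cluster} prove the following theorem. An \emph{operation} inserts an edge, deletes an edge, or adds a vertex to $T$.

\begin{theorem}\label{thm:level}
There is $\rho=c^{O(1)}2^{O(\sqrt{\log N})}$ such that the following holds for every integer $D\in[\rho,N]$. Given a graph $G$ with $m$ edges and $T=\emptyset$, we can maintain under $t\le \mathrm{poly}(N)$ operations a graph $H$ that mimics $G$ on $T$ with high probability. At most $\rho(m/D+t)$ edges are ever inserted into $H$, including its initial edges. The total time is $(m+t)(cD)^{O(1)}N^{o(1)}$.

Moreover, a separation of $H$ with separator $Z$, where $|Z|<c$, agrees on $T$ with a separation of $G$ with separator $Z\cap V(G)$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We may assume that $c\le n^\gamma$ for a small constant $\gamma$, since otherwise a static computation takes $c^{O(1)}$ time. Replace a vertex of capacity $a$ by $\min\{a,c\}$ twins. Replace an edge of capacity $a$ by $\min\{a,c\}$ new vertices, each adjacent to all twins of both endpoints. The resulting graph $G_0$ has at most $M=c^2n^2$ edges, and an update becomes $O(c^2)$ operations. Fix one twin of $s$ and one of $t$. Up to the threshold $c$, the flow value is the least order of a separation with these two twins on opposite sides. A minimum separator is a union of twin classes and so gives a minimum cut.

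\paragraph{Data Structure.}
Let $N=n^5$, $B=M^{1/k}$, $D=\lceil2\rho B\rceil$ and $M_i=M/B^i$. Let $k'\le k$ be the first index with $M_{k'}<4D$. For $i<k'$, level $i$ applies Theorem~\ref{thm:level} to $G_i$ and calls its output $G_{i+1}$. Changes to $G_{i+1}$ are operations for the next level.

Level $i$ works in epochs of at most $M_i/D$ operations. At the start of an epoch it deletes all edges of $G_{i+1}$ and is initialized again. By induction, $|G_{i+1}|\le2\rho M_i/D\le M_{i+1}$ at all times.

\paragraph{Handling Queries.}
For $i=0,1,\dots,k'-1$ in turn, add $s$ and $t$ as terminals of level $i$ and propagate the changes. If fewer than two operations remain in the epoch, start a new one first. By transitivity, $G_{k'}$ now mimics $G_0$ on $\{s,t\}$. It has fewer than $4D$ edges, so we solve the query there. By the last part of Theorem~\ref{thm:level}, the separator found, restricted to $V(G_0)$, is a minimum separator of $G_0$.

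\paragraph{Running Time.}
The first epoch of each level starts from the empty graph. Every completed epoch has at least $M_i/(2D)$ operations, and these pay for the next initialization. Thus an operation on one level causes $O(\rho)$ amortized operations on the next, and costs $(cD)^{O(1)}N^{o(1)}$ amortized time. Summing over the levels gives the stated bound.

The only randomized subroutines are Lemmas~\ref{lem:gadget} and~\ref{lem:static}. Each call uses fresh random bits and succeeds with high probability on every input. A union bound therefore applies against an adaptive adversary.
\end{proof}

\begin{corollary}\label{cor:static}
Given a graph with $m$ edges and terminals $T$, one can compute in time $c^{O(1)}m^{1+o(1)}$ a graph with $|T|c^{O(1)}m^{o(1)}$ edges that mimics it on $T$ with high probability.
\end{corollary}
\begin{proof}
Apply Theorem~\ref{thm:level} with $N=m$ and $D=\lceil4\rho\rceil$, and add the terminals. While there are more than $4\rho|T|$ edges, this at least halves their number. Repeat $O(\log m)$ times.
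\end{proof}

\section{Fully-Dynamic Decomposition into Linked Clusters}\label{sec:dec}

We partition the edges of $G$ into \emph{loose edges} and \emph{clusters}. A cluster $X$ may carry auxiliary loops. It has a terminal set $T_X\subseteq V(X)$ that contains every vertex of $X$ lying in $T$, in another cluster, or on a loose edge.

After its creation, a cluster changes only by \emph{steps}. A step removes a possibly empty edge set $P$. It then \emph{touches} some of the remaining vertices, including all of $\partial_XP$, and makes them terminals. The terminals present at creation also count as touched. In particular, a non-terminal of $X$ has never lost an edge. The \emph{parts} of $P$ are its connected components, where two edges are adjacent if they share a vertex private to $P$.

\begin{theorem}\label{thm:dec}
There is $\Gamma=2^{O(\sqrt{\log N})}$ such that, for every integer $D\in[\Gamma,N]$, such a partition can be maintained with the following guarantees, with high probability.
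\begin{enumerate}
\item[(a)] Between operations, every cluster $X$ and every $S\subseteq X$ satisfy
\[
|T_X\cap V(S)|\le\Gamma\bigl(\lambda_X(S)+|S|/D\bigr),\qquad\text{and}\qquad |S|\le D\lambda_X(S)\ \text{ if }|S|\le|X|/2 .
\]
\item[(b)] Starting from $m$ edges, over $t$ operations the total number of touches, loose edges and parts of removed sets is $O(\Gamma(m/D+t))$. The clusters have total size $O(m+Dt)$ at their creation. The time is $(m+t)D^{O(1)}N^{o(1)}$.
\end{enumerate}
\end{theorem}

Let $r=O(\log^2N)$ be the number of rounds in the cut-matching game below. We set
\[
J=\bigl\lceil\sqrt{\log_2 2N}\bigr\rceil,\qquad \kappa=\Bigl\lfloor\frac{D}{2\cdot6^Jr}\Bigr\rfloor,\qquad \epsilon=\frac1{\log_2(3N^2)},\qquad w=\Bigl\lfloor\frac{\epsilon\kappa}{10}\Bigr\rfloor .
\]
For a suitable $\Gamma$, the condition $D\ge\Gamma$ gives $w\ge1$ and $6^J+D/w\le\Gamma$.

The \emph{incidence network} of $X$ with capacity $a$ has a node for each edge $e$ and two nodes $v^-,v^+$ for each vertex $v$. It has an arc $v^-\to v^+$ of capacity $a$. For each endpoint $v$ of $e$, it has infinite arcs $e\to v^-$ and $v^+\to e$.

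\subsection{Routing tokens}\label{sec:tokens}

We use push-relabel with bounded height in the following form. Take a network in which nodes may have integer sink capacities. Keep a flow and labels $\lab(\cdot)\in\{0,\dots,h\}$, all initially zero. Tokens are \emph{released} one at a time. A token at a node $a$ repeatedly does the first of the following that applies:
\begin{enumerate}
\item It is \emph{absorbed}, if the sink of $a$ is not full.
\item It becomes \emph{stuck}, if $\lab(a)=h$.
\item It moves along a residual arc to a node of label $\lab(a)-1$, changing the flow by one unit.
\item It raises $\lab(a)$ by one.
\end{enumerate}
Whenever all tokens are at rest, the following invariants hold.
\begin{itemize}
\item[(R1)] If $\lab(a)\ge\lab(b)+2$, then there is no residual arc from $a$ to $b$. So an arc $a\to b$ is finite and saturated, and an arc $b\to a$ carries no flow.
\item[(R2)] A node with positive label has a full sink.
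\item[(R3)] Only nodes of label $h$ hold stuck tokens.
\end{itemize}
The invariants survive adding a node of label $0$ that has only outgoing arcs. They also survive deleting an arc that carries flow $f$, if we release $f$ tokens at its tail and regard $f$ tokens as having been released at its head.

A token makes at most $h$ more moves than raises. With the usual current-arc pointers, a node scans its residual arcs once for each positive label. The time is thus $O(h)$ per token, plus $O(h)$ per node of positive label and per residual arc that it has at one time.

\subsection{Static decomposition}

The \emph{weight} of a loopless edge set $P$ with terminals $T_P\subseteq V(P)$ is $W=|P|+w|T_P|$. It is at most $3N^2$.

\begin{lemma}\label{lem:static}
In time $WD^{O(1)}N^{o(1)}$ we can partition $P$ into graphs $X_0$, with the following properties. The terminals of $X_0$ include its vertices that lie in $T_P$ or in another of the graphs, and each terminal is given $w$ loops. Counting loops, the graphs have at most $2W$ edges in total. At most $W/(32D)$ of these edges are declared \emph{exceptional}. With high probability, every $S\subseteq X_0$ that has no exceptional edge and has $|S|\le|X_0|/2$ satisfies $\lambda_{X_0}(S)\ge|S|/(r\kappa)$.
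\end{lemma}
\begin{proof}
We use two known results. First, maximum flow in a directed graph with polynomially bounded integer capacities takes deterministic almost-linear time~\cite{BCK}. Second, the cut player of~\cite{KRV} proposes $r=O(\log^2N)$ bisections of a node set in near-linear time. Whatever perfect matchings across these bisections it receives, with high probability their union has at least $|S|/2$ edges leaving each set $S$ of at most half the nodes.

Let $X$ be the current graph with its loops, and let $f=|X|/(128Dr)$. Play the game on two copies of each edge. In each round, compute a maximum flow in the incidence network with capacity $\kappa$. Each edge supplies one unit for each copy on the first side, and accepts one unit for each copy on the second side.

Suppose that every round has flow value at least $|X|-f$. In each round, match the copies along flow paths and complete the matching arbitrarily. Declare the edges with an arbitrarily matched copy exceptional. There are at most $2fr=|X|/(64D)$ of them. For $S$ as in the statement, at least $|S|$ matching edges leave its copies. Each of them is a flow path through $\partial_XS$, and a vertex carries at most $r\kappa$ paths. So we can output $X_0=X$.

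Otherwise, let $S$ be the set of edges on the source side of a minimum cut in a failing round. The cut contains $v^-\to v^+$ for each $v\in\partial_XS$. Comparing its capacity with the total supply and with the total demand gives
\[
\kappa\lambda_X(S)+f<2s,\qquad\text{where } s=\min\{|S|,|X\setminus S|\}.
\]
Make $\partial_XS$ terminals. On both sides, remove the loops, add $w$ loops at each terminal that still has an edge, and recurse. A terminal private to a side already had all its loops there. So each side grows by at most $w\lambda_X(S)\le\theta s$, where $\theta=\epsilon/5$.

Both new graphs have at most $|X|-s/2$ edges, and $s>f/2$. Hence the recursion has depth $O(Dr\log N)$. With $x=|X|-s\ge s$, convexity gives
\[
(x+s)^{1+\epsilon}-(x+\theta s)^{1+\epsilon}\ge(1-\theta)(1+\epsilon)s^{1+\epsilon}\ge(1+3\theta)s^{1+\epsilon}\ge(s+\theta s)^{1+\epsilon}.
\]
So the sum of $|X|^{1+\epsilon}$ over the current graphs never increases. Their total size is therefore always at most $W^{1+\epsilon}\le2W$. The bounds on time and on exceptional edges follow.
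\end{proof}

\subsection{Pruning}

To \emph{decompose} a set $P$, remove its loops and apply Lemma~\ref{lem:static}. From each resulting $X_0$, remove the exceptional edges and touch their remaining endpoints. Exceptional edges that are not loops become loose. What remains is a new cluster $X$. A vertex is \emph{active} in $X$ if it was touched at this point or later. Every vertex of $X$ that has lost an edge of $X_0$ is active.

To \emph{certify} a set $K$ of active vertices, take the incidence network of the current $X$ with capacity $4D$. Give each node $e$ and each node $v^-$ sink capacity $1$. Give $v^+$ sink capacity equal to the number of edges at $v$. Release $D$ tokens at $x^+$ for each $x\in K$, with $h=\Theta(D\log N)$.

\begin{lemma}\label{lem:cut}
In time $|K|D^{O(1)}\log N$ we can route the tokens and find a set $P^*\subseteq X$ with the following properties. If no token is stuck, then $P^*=\emptyset$. Otherwise $P^*=\{e:\lab(e)\ge i\}$ for some $i\le h-2$. If $p$ vertices of $K$ are private to $P^*$, then $\lambda_X(P^*)\le p/4$ and $|P^*|\le2Dp$.
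\end{lemma}
\begin{proof}
A node has $O(D)$ residual arcs per unit of sink capacity. So (R2) gives the time bound, provided that we build the network only where tokens go.

Suppose that a token is stuck. Let $\mathrm{vol}_i$ be the total sink capacity of the nodes of label at least $i$. Let $\beta_i$ be the number of nodes with label in $\{i-1,i,i+1\}$. Some $i\in[2,h-2]$ has $\beta_i\le\mathrm{vol}_i/(30D)$. Otherwise $\mathrm{vol}_i$ would grow by a factor $1+1/(30D)$ every three labels, which is impossible for our choice of $h$.

Apply flow conservation to the nodes of label at least $i$.
\begin{itemize}
\item They absorb $\mathrm{vol}_i$ tokens.
\item If $\lab(x^+)>i$, then $x$ is private to $P^*$ by (R1). So at most $D(p+\beta_i)$ tokens were released at these nodes.
\item Flow enters them only at nodes of label $i$, and at most $10D$ units enter each such node.
\item A vertex $v\in\partial_XP^*$ has $\lab(v^-)\ge i-1$ and $\lab(v^+)\le i$. Unless one of its two nodes is counted in $\beta_i$, its arc is saturated and leaves the set.
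\end{itemize}
Thus $\mathrm{vol}_i+4D(\lambda_X(P^*)-\beta_i)\le Dp+11D\beta_i$. This gives $\mathrm{vol}_i/2+4D\lambda_X(P^*)\le Dp$. Finally, $|P^*|\le\mathrm{vol}_i$.
\end{proof}

Certification ends with a step. Let $P$ be the union of those parts of $P^*$ that have a private vertex in $K$. We remove $P$, touch all of $\partial_XP^*$, and decompose $P$. The terminals of $P$ are its vertices that are terminals of $X$, including those just touched.

\subsection{Proof of Theorem~\ref{thm:dec}}

\paragraph{Data Structure.}
Initially we decompose $G$. To add a terminal, touch it if it is a non-terminal of a cluster. There is at most one such cluster. To insert an edge, do this for both endpoints and make the edge loose. To delete an edge of a cluster, remove it and touch its remaining endpoints. Loose edges are deleted directly.

Each cluster keeps its active vertices in classes $K_1,\dots,K_J$. A vertex that is touched leaves its class and becomes \emph{pending}. Let $b=2^J$, so that $b^J\ge2N$. While a cluster has pending vertices, we do the following. Take the largest $j$ for which the pending vertices and $K_j,\dots,K_J$ together have at most $b^{J-j+1}$ members. Merge them all into $K_j$ and certify $K_j$.

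Between operations no vertex is pending. Any vertex of $X$ that was touched in or after the last certification of a nonempty class $K_j$ then lies in a class $K_{j'}$ with $j'>j$. We call the vertices of these classes \emph{younger} than $K_j$.

\paragraph{Correctness.}
Fix $S\subseteq X$, and let $p_j$ be the number of vertices of $K_j$ that are private to $S$. We claim that
\begin{equation}\label{eq:class}
p_j\le5\Bigl(\lambda_X(S)+|S|/D+\sum_{j'>j}p_{j'}\Bigr).
\end{equation}
Consider the flow and the set $P^*$ from the last certification of $K_j$. Call a vertex \emph{inner} if it is private to $S$, is not younger than $K_j$, and has no edge in $P^*$. An inner vertex has lost no edge since that certification. Every vertex counted in $p_j$ is inner, because the members of $K_j$ that had an edge in $P^*$ were removed or touched.

Let $Y$ consist of the edges of $S\setminus P^*$ and both nodes of each inner vertex. By (R1) and (R3), $Y$ holds no stuck token. Its sink capacity is at most $5|S|$. Flow leaves $Y$ only on arcs $e\to v^-$ where $v$ is not inner. Such a vertex $v$ lies in $\partial_XS$ or is younger than $K_j$; note that if it has an edge in $P^*$, then it was on the boundary of $P^*$ and was touched. If $\lab(v^-)=h$, these arcs carry no flow by (R1). Otherwise $v^-$ receives at most $4D+1\le5D$ units. At least $Dp_j$ tokens were released in $Y$, so~\eqref{eq:class} follows.

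Applying~\eqref{eq:class} for $j=J,\dots,1$ gives
\[
\lambda_X(S)+\sum_jp_j\le6^J\bigl(\lambda_X(S)+|S|/D\bigr).
\]
A terminal that is private to $S$ and not active has all its $w$ loops in $S$. This proves the first bound in (a).

A vertex that is private to $S$ but lies in $\partial_{X_0}S$ has lost an edge, so it is active. For $|S|\le|X|/2$, Lemma~\ref{lem:static} therefore gives
\[
2\cdot6^J|S|/D\le|S|/(r\kappa)\le\lambda_{X_0}(S)\le6^J\bigl(\lambda_X(S)+|S|/D\bigr).
\]
This is the second bound in (a).

\paragraph{Running Time.}
Let $q$ count the touches made so far, other than those of the terminals supplied by Lemma~\ref{lem:static}. Consider a certification that removes $P$. Let $p'\ge p$ be the number of active vertices private to $P$. These vertices leave the cluster, so the sum of $p'$ over all certifications is at most $q$.

The private terminals of $P$ that are not active already have their loops in $P$. So the weight that is decomposed is at most $2Dp+w(p/4+p')\le4Dp'$. This yields at most $p'/8$ exceptional edges, and so at most $p'/4$ touches. The step itself touches at most $p'/4$ vertices. Hence
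\[
q\le2t+m/(16D)+q/2 .
\]
So $q=O(m/D+t)$ at every moment, and in particular the process terminates. The total weight decomposed is $O(m+Dt)$. Lemma~\ref{lem:static} supplies $O((m+Dt)/w)$ terminals in total. Each removed part is a deleted edge or has a private active vertex. This proves the counts in (b).

By the choice of $j$, at least a $1/b$ fraction of each merged class moves to a class of smaller index or ceases to be pending. A vertex makes at most $J$ such moves per touch. So the certified sets have total size at most $bJq$, and Lemmas~\ref{lem:static} and~\ref{lem:cut} give the time bound. \qed

\section{Exact Vertex Sparsifiers for a Linked Cluster}\label{sec:cluster}

This section proves the following lemma, which is the core of the paper.

\begin{lemma}\label{lem:cluster}
Let $X$ be a cluster from Theorem~\ref{thm:dec}. Suppose that it is created with $m_X$ edges, and that its touches and removed parts number $q$ in total. We can maintain a graph $H_X$ that mimics $X$ on $T_X$ between operations, with high probability. At most $q(c\Gamma)^{O(1)}$ edges are ever inserted into $H_X$, and the total time is $(m_X+q)(cD)^{O(1)}$.
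\end{lemma}

We use the parameters
\[
\nu=cD,\qquad c'=3\Gamma c,\qquad \nu'=(\nu+1)c'+\nu,\qquad \sigma=c'+1 .
\]

\subsection{Enclosures, groups and flaps}

An \emph{enclosure} of a vertex set $U$ is a set $L\supseteq U$ with $|N(L)|\le c'$ and $|E(L)|\le\nu'$. It is \emph{tight} if $|E(L)|\le\nu$.

\begin{lemma}\label{lem:test}
There is a deterministic test, running in time $\mathrm{poly}(\nu',|U|)$, that either returns an enclosure of $U$ or correctly reports that $U$ has no tight enclosure.
\end{lemma}
\begin{proof}
Take the incidence network with capacity $\nu+1$. Join a source to $u^+$ by an infinite arc for each $u\in U$, and join each edge node to a sink by a unit arc. The minimum cut has value $\min_{L\supseteq U}\bigl((\nu+1)|N(L)|+|E(L)|\bigr)$. A tight enclosure has value at most $\nu'$, and every set of value at most $\nu'$ is an enclosure.

Run at most $\nu'+1$ augmentations. Each search stops at the first edge node whose sink arc is free, so it visits at most $\nu'+1$ edge nodes. If a search fails, take $L=\{v:v^+\text{ was reached}\}$.
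\end{proof}

The following objects are computed once, when $X$ is created. A vertex $v$ is \emph{light} if the test returns an enclosure $L_v$ of $\{v\}$.

\begin{lemma}\label{lem:groups}
In time $m_X(cD)^{O(1)}$ we can partition the light vertices into \emph{groups} and \emph{flaps}, with the following properties.
\begin{enumerate}
\item A group is connected, has no tight enclosure, and is covered by at most $c'+2$ known enclosures.
\item A flap is a whole connected component of the subgraph induced by the light vertices, and it has a known enclosure.
\end{enumerate}
\end{lemma}
\begin{proof}
Root a spanning tree of each component of the light vertices, and process it from the leaves up. Let $U_v$ consist of $v$ and the sets $U_u$ of its \emph{open} children $u$. Test $U_v$. If an enclosure is returned, then $v$ is open. Otherwise $U_v$ becomes a group. A light vertex has at most $\nu'$ children, so all tested sets have size $\mathrm{poly}(\nu')$.

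The set $U_u$ of an open child is connected and adjacent to $v\in L_v$. So it either lies inside $L_v$ or contains a vertex of $N(L_v)$. These sets are disjoint, so at most $c'$ of them are of the second kind. Their enclosures, together with $L_v$, cover $U_v$.

Suppose that the root is open. If its set is the whole component, then the component is a flap. Otherwise the set is adjacent to a group. We merge it into that group and add its enclosure to the cover.
\end{proof}

\subsection{Data Structure}

\paragraph{Pieces.}
We keep disjoint edge sets $Q\subseteq X$, called \emph{pieces}, each with $\lambda_X(Q)\le c'$ and $|Q|\le\nu'$. Edges removed from $X$ are also removed from their pieces. This never increases $\lambda_X(Q)$.

To \emph{mark} an enclosure $L$, let $S$ be the set of current edges incident with $L$. Then $\lambda_X(S)\le c'$ and $|S|\le\nu'$, even if $L$ was computed earlier. For each piece $Q$ that meets $S$, do the following. If $\lambda_X(S\setminus Q)\le\lambda_X(S)$, replace $S$ by $S\setminus Q$. Otherwise replace $Q$ by $Q\setminus S$, which strictly decreases $\lambda_X(Q)$ by~\eqref{eq:posi}. Finally make $S$ a piece, if it is nonempty. From now on, every edge at $L$ lies in a piece for as long as it remains in $X$.

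\paragraph{The marking network.}
This network is built from $X$ at its creation. It has nodes $v^-,v^+$ for each vertex $v$, and a node for each group. Its arcs are as follows:
\begin{itemize}
\item $v^-\to v^+$, of capacity $\sigma$, for each vertex $v$;
\item $u^+\to v^-$ and $v^+\to u^-$, of infinite capacity, for each edge $uv$ that is not a loop;
\item $v^+\to g$, of infinite capacity, for each vertex $v$ of a group $g$.
\end{itemize}
Each group has sink capacity $1$, and there are no other sinks. We route tokens as in Section~\ref{sec:tokens}, with $h=4\nu+2c+2c'+2$. Whenever a group absorbs a token, we mark all enclosures in its cover. Arcs are not deleted when their edges leave $X$.

\paragraph{Handling Touches.}
Each time a vertex $x$ is touched, we do the following.
\begin{enumerate}
\item Delete the arc $x^-\to x^+$ if it is still present. If $x$ lies in a flap, mark the enclosure of that flap.
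\item Test $\{x\}$ in the current graph $X$. If the test returns an enclosure $L$, then:
\begin{itemize}
\item mark $L$, and mark the enclosure of each flap that meets $N(L)$;
\item add a new \emph{source} node with infinite arcs to $v^-$ for all current neighbors $v$ of $x$, and release $c\sigma$ tokens there.
\end{itemize}
\end{enumerate}

\paragraph{The sparsifier.}
Let $C$ be the set of edges of $X$ that lie in no piece. Form $X^*$ from $X$ by replacing $C$ with $c$ new vertices, called \emph{centers}. Join each center to every vertex of $V(C)$ that is a terminal or lies on a piece.

The graph $H_X$ is obtained from $X^*$ by replacing each piece $Q$ with its gadget from Lemma~\ref{lem:gadget}, for the terminal set $\partial_XQ\cup(T_X\cap V(Q))$. We recompute the gadget at the end of an operation if $Q$ is new, has lost edges, or has had a private vertex touched. In all other cases its terminal set can only shrink, so the old gadget remains valid.

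\subsection{Correctness}

\begin{lemma}\label{lem:uncross}
Between operations, let $(L,Z,R)$ be a separation of $X$ with $|Z|<c$ and $|E(L)|\le|E(R)|$. Then there is a separation $(L',Z',R')$ that agrees with it on $T_X$, has $|Z'|\le|Z|$, and has every edge of $E(L')$ in a piece.
\end{lemma}
\begin{proof}
Move to $R$ every component of $L$ that contains no terminal. Let $A=L\cap T_X$ and $L^\circ=L\setminus T_X$. We have $\lambda_X(E(L))<c$ and $|E(L)|\le|X|/2$. So Theorem~\ref{thm:dec}(a) gives $|E(L)|\le\nu$ and $|A|\le2\Gamma c$. In particular, $|A\cup Z|\le c'$.

\smallskip\noindent\emph{Few groups meet $L^\circ$.}
No vertex of $L^\circ$ has lost an edge, and $N(L^\circ)\subseteq A\cup Z$. So $L^\circ$ was already a tight enclosure when $X$ was created. Hence all its vertices are light, and it contains no whole group. Groups are connected and disjoint, and each group that meets $L^\circ$ contains a vertex of $N(L^\circ)$. Thus at most $c'$ groups meet $L^\circ$.

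\smallskip\noindent\emph{The edges at $A$ are in pieces.}
Let $x\in A$. When $x$ was last touched, the set $L^\circ\cup\{x\}$ had the same incident edges as it has now. It was therefore a tight enclosure, and the test succeeded. So the edges at $x$ are in pieces, and $x$ has a source $s_x$ whose arcs lead exactly to its current neighbors.

\smallskip\noindent\emph{The edges at flap vertices of $L^\circ$ are in pieces.}
Let $v\in L^\circ$ lie in a flap $F$. If a vertex of $F$ was ever touched, then the enclosur of $F$ was marked. Otherwise, since $F$ is connected and $v$ is still present, no vertex of $F$ has lost an edge. Follow a path inside $L$ from $v$ to a terminal, and let $x$ be its first vertex outside $F$. Then $x$ is not light, so $x\in A$. Consider the enclosure found at the last touch of $x$. The flap $F$ is connected and adjacent to $x$, so it lies inside this enclosure or contains one of its neighbors. In both c ases the edges at $v$ were marked.

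\smallskip\noindent\emph{A gap in the labels.}
Consider the nodes $v^-$ and $v^+$ for $v\in L\cup Z$, the groups that meet $L^\circ$, and the sources $s_x$ for $x\in A$. There are at most $2(2\nu+c)+2c'=h-2$ of them. So some label $i\in\{1,\dots,h-1\}$ occurs on none of them. Call each of these nodes \emph{high} if its label exceeds $i$, and \emph{low} otherwise. By (R1), arcs from high to low nodes are finite and saturated, and arcs from low to high nodes carry no flow. Define
\[
Z_{\rm old}=\{v\in Z\setminus T_X: v^-\text{ is low}\},\qquad
Z_{\rm new}=\{v\in L^\circ: v^-\text{ is high and }v^+\text{ is low}\}.
\]

Let $Y$ be the set of low nodes among $v^-$ for $v\in L\cup Z$, $v^+$ for $v\in L^\circ$, and $s_x$ for $x\in A$. By (R3), no token rests in $Y$. If $a$ of the sources are low, then at least $\sigma|Z_{\rm new}|+ac\sigma$ units enter $Y$ or are released in it.

The arcs $v^-\to v^+$ of terminals have been deleted. So flow leaves $Y$ only through the arcs $v^-\to v^+$ with $v\in Z_{\rm old}$, or into low groups. Each low group holds at most one token. Therefore
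\[
\sigma|Z_{\rm new}|+ac\sigma\le\sigma|Z_{\rm old}|+c'<\sigma(|Z_{\rm old}|+1).
\]
Since $|Z_{\rm old}|<c$, we get $a=0$ and $|Z_{\rm new}|\le|Z_{\rm old}|$.

\smallskip\noindent\emph{The new separation.}
Set
\[
L'=A\cup\{v\in L^\circ:v^+\text{ is high}\},\qquad Z'=(Z\setminus Z_{\rm old})\cup Z_{\rm new},
\]
and let $R'$ be the set of remaining vertices. Terminals keep their sides, and $|Z'|\le|Z|$. If $u$ is adjacent to a vertex of $L'$, then an infinite arc leads from a high node to $u^-$. So $u^-$ is high, and $u\in L'\cup Z'$. Thus $(L',Z',R')$ is a separation.

Finally, suppose that $v\in L'\cap L^\circ$ lies in a group $g$. Then $g$ is high. By (R2) it has absorbed a token, so its cover was marked. The other vertices of $L'$ were treated above.
\end{proof}

\begin{lemma}\label{lem:mimic}
Between operations, $H_X$ mimics $X$ on $T_X$.
\end{lemma}
\begin{proof}
By gluing, it suffices to prove this for $X^*$. Given a separation of $X$ of order less than $c$, apply Lemma~\ref{lem:uncross}, exchanging the roles of the two sides if necessary. No edge of $C$ meets $L'$. So putting the centers in $R'$ gives a separation of $X^*$.

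Conversely, a separation of $X^*$ of order less than $c$ leaves some center outside $Z$, say in $R$. All neighbors of that center lie in $Z\cup R$. Drop the centers and put the remaining vertices of $C$ in $R$. This gives a separation of $X$.
\end{proof}

\subsection{Recourse and Running Time}

\begin{proof}[Proof of Lemma~\ref{lem:cluster}]
A touch adds at most $(c+1)\sigma$ tokens, including those created by deleting an arc. Each token fills at most one group, and then at most $c'+2$ enclosures are marked. The touch itself marks at most $c'+2$ more. So there are $q(c\Gamma)^{O(1)}$ marks, and at most that many pieces.

We next count gadget computations. A touched vertex is private to at most one piece. A piece $Q$ can lose edges with a decrease in $\lambda_X(Q)$ at most $c'$ times. The remaining case is that a step removes a set $P$ that meets $Q$ while $\lambda_X(Q)$ stays the same. Then every vertex of $\partial_XQ$ remains in the cluster. So any vertex of $Q$ that is private to $P$ is also private to $Q$. Hence $Q$ contained a whole part of $P$, and we charge the computation to that part. In total there are $q(c\Gamma)^{O(1)}$ gadget computations. By Theorem~\ref{thm:dec}(a), each has at most $c'+\Gamma(c'+\nu'/D)=(c\Gamma)^{O(1)}$ terminals, so each gadget has $(c\Gamma)^{O(1)}$ edges.

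A vertex is joined to the centers only when it is touched or lies on the boundary of a newly marked edge set. It stays joined until it has no edge in $C$, and $C$ only shrinks. So the centers account for $q(c\Gamma)^{O(1)}$ insertions as well.

The marking network has $O(m_X+q\nu')$ arcs. Routing therefore takes $O(h(m_X+q\nu'+qc\sigma))$ time in total. Each test, mark and gadget takes $(cD)^{O(1)}$ time, since $D\ge\Gamma$. Lemma~\ref{lem:mimic} completes the proof.
\end{proof}

\subsection{Putting the parts together}

\begin{proof}[Proof of Theorem~\ref{thm:level}]
Maintain the partition of Theorem~\ref{thm:dec}, and apply Lemma~\ref{lem:cluster} to each cluster. Let $H$ be the union of the loose edges and the graphs $H_X$. Auxiliary loops do not affect separations, so by gluing, $H$ mimics $G$ on $T$.

By Theorem~\ref{thm:dec}(b), the values $q$ sum to $O(\Gamma(m/D+t))$ over all clusters, and the values $m_X$ sum to $O(m+Dt)$. This gives the time bound, and it gives the bound on insertions with $\rho=(c\Gamma)^{O(1)}$.

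Gadgets use only vertices of $G$. When the proofs of Lemmas~\ref{lem:gadget} and~\ref{lem:mimic} lift a separation from $H$ to $G$, they change its separator only by dropping centers. This proves the last assertion.
\end{proof}

\end{document}
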